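\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Almost-sure proportion of real eigenvalues of random tridiagonal matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real $n\times n$ tridiagonal matrices with bounded i.i.d.\ coefficients, whose off-diagonal entries stay away from zero but may take both signs. The basic example is the random sign model of Feinberg and Zee, where simulations put about one eigenvalue in five on the real axis. We prove that the proportion of exactly real eigenvalues converges almost surely to the mass of $\RR$ under the limiting eigenvalue distribution. This mass is positive, except in one degenerate case where the spectrum lies on a vertical line. No regularity of the law is assumed. We also identify the support of the real component, and determine the expected local counts up to $O(\log n)$.
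\end{abstract}

\maketitle

\section{Introduction}

The random hopping matrix of Feinberg and Zee~\cite{FZ} has zero diagonal and independent random signs on the two neighbouring diagonals. The spectrum of the infinite matrix is two-dimensional: it contains the unit disc~\cite{CCL}. Goldsheid and Khoruzhenko~\cite{GK} proved that the eigenvalues of the finite matrices have a limiting distribution. Amir, Hatano and Nelson~\cite{AHN} observed numerically that close to $20\%$ of these eigenvalues are real, and as many are purely imaginary. In contrast, a full real Gaussian matrix has on average only about $\sqrt{2n/\pi}$ real eigenvalues~\cite{EKS}. Linear growth of the number of real eigenvalues has also been found numerically in the localized phases of other non-Hermitian models~\cite{X}.

The aim of this article is to prove that a positive proportion of the eigenvalues is real, for the following general model. Let $(a_k,b_k)_{k\ge1}$ be i.i.d.\ pairs whose law has compact support $S\subset\RR\times(\RR\setminus\{0\})$, with at least two points. Let $J_n$ be a real tridiagonal $n\times n$ matrix with
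$$J_n(k,k)=a_k,\qquad J_n(k,k-1)\,J_n(k-1,k)=b_k .$$
Its characteristic polynomial $P_n$ is given by $P_{-1}=0$, $P_0=1$ and
\begin{equation}\label{rec}
P_k(z)=(z-a_k)P_{k-1}(z)-b_kP_{k-2}(z).
\end{equation}
Eigenvalues are always counted with multiplicity. A diagonal conjugation makes both off-diagonal entries equal to $\sqrt{b_k}$. So the eigenvalues have modulus at most $\max_S|a|+2\max_S|b|^{1/2}$, and they are all real if $b_1>0$ almost surely.

We shall use \cite[Theorem~1.1]{GK}: \emph{almost surely, the normalized eigenvalue counting measure of $J_n$ converges weakly to a deterministic probability measure $\nu$; this measure has no atoms, and $\gamma(z):=\int\log|z-w|\,d\nu(w)$ is the Lyapunov exponent of~\eqref{rec}.} We write $\nu_\RR$ for the restriction of $\nu$ to $\RR$.

Weak convergence bounds the number of real eigenvalues from above only, and does not say whether $\nu_\RR\neq0$. The usual lower bound comes from the indefinite form for which $J_n$ is self-adjoint. It is the modulus of the signature $\sum_k\sgn(b_2\cdots b_k)$, which is typically $O(\sqrt n)$ as soon as $\PP(b_1<0)>0$. The closest rigorous result is due to Goldsheid and Sodin~\cite{GS}. They proved that the eigenvalues of the Hatano--Nelson model are exactly real in the region where the Lyapunov exponent exceeds the asymmetry parameter. There all the $b_k$ are positive, and the eigenvalues are compared with those of a symmetric matrix. No such comparison is available here. To our knowledge, neither the existence nor the positivity of a limiting proportion had been proved for the sign model.

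We establish both.

\begin{theo}\label{main}
Almost surely, the measure
$$\frac1n\sum_{\lambda\in\RR,\ P_n(\lambda)=0}\delta_\lambda$$
converges weakly to $\nu_\RR$. In particular, the proportion of real eigenvalues tends to $\nu(\RR)$.
\begin{itemize}
\item {\bf Degenerate case:} if $a_1$ is constant and $b_1<0$ almost surely, then $J_n$ has at most one real eigenvalue.
\item {\bf All other cases:} $\nu(\RR)>0$.
\end{itemize}
\end{theo}

To locate the real eigenvalues, we regard the elements of $S$ as letters. To a letter $s=(a,b)$ and a word $u=s_1\dots s_m$ we attach the matrices
$$T_s(z):=|b|^{-1/2}\begin{pmatrix}z-a&-b\\1&0\end{pmatrix},\qquad M_u(z):=T_{s_m}(z)\cdots T_{s_1}(z),$$
of determinant $\pm1$. The word $u$ is \emph{elliptic} at $x\in\RR$ if $\det M_u=1$ and $|\tr M_u(x)|<2$. Let $\mathcal E$ be the set of real numbers at which some word is elliptic.

\begin{theo}\label{support}
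If $\PP(b_1<0)>0$, the support of $\nu_\RR$ is the closure of $\mathcal E$.
\end{theo}

For the sign model this support is the whole segment $[-2,2]$ (Corollary~\ref{signs}). Both theorems rest on the following estimates, where $R_n(\chi)$ denotes the sum of $\chi(\lambda)$ over the real eigenvalues of $J_n$.

\begin{theo}\label{local}
There is a set $\mathcal C\subset\RR$ of at most three points such that the following holds for every compact interval $I\subset\RR\setminus\mathcal C$.
\begin{enumerate}
\item For every $B>0$ there is $A>0$ such that, with probability $1-O(n^{-B})$, no disc of radius $n^{-A}$ centred in $I$ contains two eigenvalues of $J_n$.
\item For every $C^2$ function $\chi$ supported in $I$,
$$\EE R_n(\chi)=n\int\chi\,d\nu_\RR+O(\log n),$$
and almost surely $R_n(\chi)=n\int\chi\,d\nu_\RR+O(\sqrt n\log^2n)$.
\end{enumerate}
\end{theo}

For symmetric matrices, a polynomial lower bound on the spacings was obtained by Bourgain~\cite{Bo}; see~\cite{Han} for recent work on local statistics. Our proof of (1) uses Montel's theorem and does not need self-adjointness. The logarithmic error in (2) is what gives positivity. If $\nu_\RR$ vanished on an interval, this interval would contain $O(\log n)$ real eigenvalues on average. We show that the fluctuations of a winding number force at least $c\sqrt n$ of them.

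\subsection*{Road map}
Section~\ref{products} collects the estimates on transfer matrices. The separation of the eigenvalues is proved in Section~\ref{separation}. In Section~\ref{counting} we couple the eigenvalue counts with a finitely dependent process, which yields Theorem~\ref{local}(2) and the convergence in Theorem~\ref{main}. Positivity is the subject of Section~\ref{positivity}, and Section~\ref{converse} completes the proof of Theorem~\ref{support}. We return to the model of~\cite{AHN} in Section~\ref{connections}.

\section{Products of transfer matrices}\label{products}

We identify the line spanned by $v=(v_1,v_2)\in\CC^2\setminus\{0\}$ with the point $v_1/v_2$ of the Riemann sphere, and use the chordal distance $d(v,v'):=|\det(v,v')|/(|v||v'|)$. Two lines have unit representatives with $|v-v'|\le2d(v,v')$. If $|\det M|=1$ and $v,v'$ are unit vectors, then $\|M^{-1}\|=\|M\|$ and
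\begin{equation}\label{dist}
d(Mv,Mv')=\frac{d(v,v')}{|Mv|\,|Mv'|}.
\end{equation}

Write $T_k:=T_{(a_k,b_k)}$. It acts on the sphere by $w\mapsto z-a_k-b_k/w$. For $0\le k\le n$, set
$$g_k(z):=T_k\cdots T_1\cdot\infty=\frac{P_k(z)}{P_{k-1}(z)},\qquad h_k(z):=T_{k+1}^{-1}\cdots T_n^{-1}\cdot0 .$$
These are independent rational functions with real coefficients, of degrees $k$ and $n-k$. The determinant of the vectors $T_k\cdots T_1e_1$ and $T_{k+1}^{-1}\cdots T_n^{-1}e_2$ is a nonzero constant multiple of $P_n$. Hence, for each $k$, the eigenvalues of $J_n$ are the solutions of $g_k(z)=h_k(z)$, with the same multiplicities.

\begin{lemma}\label{critical}
For all real $x$ outside a set $\mathcal C$ of at most three points, the group generated by the $T_s(x)$, $s\in S$, is unbounded and preserves no finite nonempty set of lines.
\end{lemma}

\begin{proof}
A bounded group preserves a scalar product, hence its two complex isotropic lines. A group preserving a finite set of at least three lines is bounded. So if the conclusion fails, the group preserves a set of one or two points of the sphere.

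Fix distinct letters $(a,b)$ and $(a',b')$. If one of the two matrices exchanges two points, its trace vanishes, so $x\in\{a,a'\}$. Otherwise they have a common fixed point $w$. It is neither $0$ nor $\infty$, and $x=w+a+b/w=w+a'+b'/w$. This determines $w$, and then $x$.
\end{proof}

From now on $I$ is a compact interval disjoint from $\mathcal C$. The letters $c$ and $C$ denote positive constants which may change from line to line and never depend on $n$ or on the randomness. We denote by $M_m(z)$ a product of $m$ independent copies of $T_1(z)$, or of $m$ independent copies of $T_1(z)^{-1}$. The next estimates go back to Le Page~\cite{LP} and Guivarc'h~\cite{Gu}. We include the proof because we need them uniformly in $z$.

\begin{lemma}\label{basic}
There are a bounded complex neighbourhood $U$ of $I$ and exponents $\alpha,\beta\in\,]0,1]$ such that, for all $z\in U$, all unit vectors $v\in\CC^2$, all points $w,w'$ of the sphere and all $\varepsilon>0$,
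\begin{gather}
\EE\,|M_mv|^{-2\alpha}\le Ce^{-cm},\label{growth}\\
\EE\,d(M_mw,M_mw')^\alpha\le Ce^{-cm},\label{forget}\\
\PP\bigl(d(M_mw,w')\le\varepsilon\bigr)\le C(\varepsilon^\beta+e^{-cm}).\label{holder}
\end{gather}
\end{lemma}

\begin{proof}
Let $x\in I$. Under the conclusions of Lemma~\ref{critical}, Furstenberg's theorem says that $m^{-1}\EE\log|M_m(x)v|$ converges to a positive limit, uniformly over real unit vectors $v$ \cite[Part A, Theorem II.4.1 and Corollary III.3.4]{BL}. Choose $m_0$ such that $\EE\log|M_{m_0}(x)v|\ge2$ for all of them. A complex unit vector has a real or imaginary part of norm at least $1/\sqrt2$. By continuity, $\EE\log|M_{m_0}(z)v|\ge1$ for all complex unit vectors $v$ and all $z$ near $x$. Since this logarithm is bounded, $\EE|M_{m_0}(z)v|^{-2\alpha}\le1-\alpha$ for small $\alpha$. Iterating, and covering $I$ by finitely many such neighbourhoods, we get~\eqref{growth}. Then \eqref{forget} follows from~\eqref{dist} and the Cauchy--Schwarz inequality.

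Fix $\Lambda\ge2$ bounding the norms of the $T_s^{\pm1}$ and of their derivatives on $U$. For $\varepsilon<1$, let $r:=\min(m,\lfloor\log(1/\varepsilon)/\log\Lambda\rfloor)$. Write $M_m=NM'$, where $N$ has $r$ factors, and let $v,v'$ be unit representatives of $M'w$ and $w'$. If $d(Nv,v')\le\varepsilon$, then
$$|N^{-1}v'|\le|Nv|^{-1}+2\varepsilon\Lambda^r\le|Nv|^{-1}+2 .$$
Thus $|Nv|\le1$ or $|N^{-1}v'|\le3$. By~\eqref{growth} each of these events has probability at most $Ce^{-cr}$, which proves~\eqref{holder}.
\end{proof}

We also need to know that a long product is usually almost constant on a given small disc.

\begin{lemma}\label{stable}
Let $D=D(z_0,\rho)\subset U$, and let $w$ be a point of the sphere. With probability at least $1-Cm\rho^c$, we have $d(M_m(z)w,M_m(z_0)w)\le\rho^{1/2}$ for all $z\in D$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. Let $r:=\lfloor\log(1/\rho)/(10\log\Lambda)\rfloor$, so that $\Lambda^r\le\rho^{-1/10}$. For a product $N$ of at most $r$ factors, any $v$ and any $z\in D$,
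$$d(N(z)v,N(z_0)v)\le r\Lambda^{2r}\rho\le\rho^{3/4}.$$
Cut $M_m$ into blocks $N_1,N_2,\dots$ of length $r$ and a last shorter block. Let $v_j$ be a unit representative of $N_j(z_0)\cdots N_1(z_0)w$. Let $\delta_j$ be the supremum over $z\in D$ of the distance from $v_j$ to $N_j(z)\cdots N_1(z)w$.

By~\eqref{growth}, with probability at least $1-Cm\rho^c$, all full blocks satisfy $|N_{j+1}(z_0)v_j|\ge2$. Suppose this holds and $\delta_j\le2\rho^{3/4}$. Every unit vector $v$ with $d(v,v_j)\le\delta_j$ then satisfies $|N_{j+1}(z_0)v|\ge2-2\Lambda^r\delta_j\ge1$. By~\eqref{dist}, $\delta_{j+1}\le\delta_j/2+\rho^{3/4}\le2\rho^{3/4}$. As $\delta_0=0$, this bound holds after every full block. After the last block the distance is at most $2\Lambda^{2r}\rho^{3/4}+\rho^{3/4}\le\rho^{1/2}$.
\end{proof}

\section{Separation of the eigenvalues}\label{separation}

This section proves Theorem~\ref{local}(1). Let $y:=n^{-K}$, where $K$ is a large constant to be chosen at the end, and let $n$ be large. Take a regular grid $(x_j)$ of $I$, containing the endpoints, with step between $y/2$ and $y$. Set $D_j:=D(x_j,4y)$. We call $j$ \emph{bad} if, for some $x\in I$ with $|x-x_j|\le y$, the disc $D(x,y^2)$ contains two eigenvalues. We have to show that bad indices are unlikely to exist.

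\subsection{Two stopping times}
Let $\sigma_j$ be the smallest $k\in[1,n]$ such that $g_k$ takes the value $0$ or $1$ in $D_j$. Let $\tau_j$ be the largest $k\in[0,n-1]$ such that $h_k$ takes the value $\infty$ or $1$ in $D_j$. If there is no such $k$, we put $\sigma_j=+\infty$ or $\tau_j=-\infty$. The event $\{\sigma_j=k\}$ is independent of $h_k$, and $\{\tau_j=k\}$ is independent of $g_k$.

A point belongs to a bounded number of discs $D_j$, and the functions $g_k,h_k$ in these definitions are non-constant of degree at most $n$. Therefore, although there are about $1/y$ discs,
\begin{equation}\label{few}
\#\{j:\sigma_j<+\infty\}+\#\{j:\tau_j>-\infty\}\le Cn^2 .
\end{equation}

The poles of $g_k$ are the zeros of $g_{k-1}$. So for $1\le k<\sigma_j$, the function $g_k$ omits $0$, $1$ and $\infty$ in $D_j$. By Montel's theorem, meromorphic functions on the unit disc which omit these values have uniformly bounded spherical derivative on $D(0,3/4)$. Applying one more matrix changes only the constant. The same reasoning applies to $h_k$, whose zeros are the poles of $h_{k+1}$. We obtain:
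\begin{equation}\label{lip}
\text{$g_k$ for $k\le\sigma_j$, and $h_k$ for $k\ge\tau_j$, are $(C/y)$-Lipschitz on $D(x_j,3y)$.}
\end{equation}

\subsection{Discs reached early}
The idea is that a nearly double eigenvalue forces $h_k(x_j)$ to be close to a near-critical value of $g_k$. As in Yomdin's quantitative version of Sard's theorem~\cite{Y}, these values form a small set.

\begin{lemma}\label{early}
The probability that some bad $j$ satisfies $\sigma_j\le3n/4$ or $\tau_j\ge n/4$ is at most $Cn^3(y^c+e^{-cn})$.
\end{lemma}

\begin{proof}
Fix $j$ and $k\le3n/4$, and condition on the first $k$ letters, assuming that $\sigma_j=k$. Set $w:=h_k(x_j)$. By Lemma~\ref{stable}, outside an event of probability $Cny^c$, the function $h_k$ stays within distance $2y^{1/2}$ of $w$ on $D_j$. Suppose that this holds and that $j$ is bad, with eigenvalues $z_1,z_2\in D(x,y^2)$.

Compose $g_k$ and $h_k$ with a rotation of the sphere sending $w$ to $0$, and call the results $G$ and $H$. Then $|H|\le3y^{1/2}$ on $D_j$. Since $G(z_1)=H(z_1)$, \eqref{lip} gives a constant $c_0\in\,]0,1]$ such that $|G|\le1$ on $D(x,c_0y)$. On this disc we can write
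$$G(z)-H(z)=(z-z_1)(z-z_2)F(z),$$
with $F$ holomorphic. The maximum principle gives $|F|\le Cy^{-2}$, and Cauchy's estimates give $|F'(x)|\le Cy^{-3}$ and $|H'(x)|\le Cy^{-1/2}$. It follows that $|G(x)|\le C_1y^{1/2}$ and $|G'(x)|\le C_1y^{-1/2}$ for some constant $C_1$. In terms of the rotation-invariant spherical derivative $g^\#:=|g'|/(1+|g|^2)$, this reads
$$d(g_k(x),w)\le C_1y^{1/2},\qquad g_k^\#(x)\le C_1y^{-1/2}.$$

The set $Z:=\{t\in[x_j-y,x_j+y]:g_k^\#(t)\le C_1y^{-1/2}\}$ depends only on the first $k$ letters. It is defined by a polynomial inequality of degree at most $4n$, so it is a union of at most $4n+1$ intervals. The image of each of them under $g_k$ has diameter at most $2C_1y^{1/2}$. Hence $w$ lies within $3C_1y^{1/2}$ of one of at most $4n+1$ points determined by the conditioning. Since $n-k\ge n/4$, \eqref{holder} bounds the probability of this by $Cn(y^{\beta/2}+e^{-cn})$.

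We have shown that
$$\PP(j\text{ is bad},\ \sigma_j=k)\le Cn(y^c+e^{-cn})\,\PP(\sigma_j=k).$$
We sum over $j$ and $k\le3n/4$, using~\eqref{few}. The case $\tau_j\ge n/4$ is identical, with the roles of $g_k$ and $h_k$ exchanged.
\end{proof}

\subsection{The remaining discs}

\begin{lemma}\label{late}
The probability that some bad $j$ satisfies $\sigma_j>3n/4$ and $\tau_j<n/4$ is $O(y)$.
\end{lemma}

\begin{proof}
Take a finer grid of $I$, with step at most $y^2$ and $O(y^{-2})$ points. If such a $j$ exists, some eigenvalue is within $2y^2$ of a point $x'$ of the finer grid, and both lie in $D(x_j,3y)$. The functions $g_k$ and $h_k$ agree at this eigenvalue. So \eqref{lip} gives
\begin{equation}\label{close}
d(g_k(x'),h_k(x'))\le Cy\qquad\text{for all }k\in[n/4,3n/4].
\end{equation}
It is enough to show that, for a fixed $x'$, this has probability $O(y^3)$.

Let $q:=\lceil3/\beta\rceil$ and $\ell:=\lfloor n/(5q)\rfloor$. Choose $q$ integers $k_i\in[n/4,3n/4]$ at mutual distances at least $2\ell$. At the point $x'$, put
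$$\tilde g_i:=T_{k_i}\cdots T_{k_i-\ell+1}\cdot\infty,\qquad \tilde h_i:=T_{k_i+1}^{-1}\cdots T_{k_i+\ell}^{-1}\cdot0 .$$
These $2q$ points are independent. By~\eqref{forget}, outside an event of probability $Cy^{-\alpha}e^{-c\ell}$, they are within $y$ of $g_{k_i}(x')$ and $h_{k_i}(x')$ respectively. Then \eqref{close} implies $d(\tilde g_i,\tilde h_i)\le Cy$ for all $i$. By~\eqref{holder}, this has probability at most $C(y^\beta+e^{-c\ell})^q$. Both bounds are $O(y^3)$.
\end{proof}

The exponents $c$ in these lemmas do not depend on $K$. For $K$ large enough both probabilities are therefore $O(n^{-B})$. This proves Theorem~\ref{local}(1), with $A=2K$.

\section{Coupling with a finitely dependent process}\label{counting}

For a function $\psi$ on $\CC$, let $L_n(\psi)$ be the sum of $\psi(\lambda)$ over all the eigenvalues of $J_n$. We first estimate $L_n(\psi)$ for test functions which may vary on polynomially small scales.

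\begin{prop}\label{linear}
Fix $A'>0$. Let $\psi$ be a real $C^2$ function with compact support in $U$, such that $|\psi|\le1$ and $|\Delta\psi|\le n^{A'}$. Then, with $C$ independent of $\psi$,
$$\Bigl|\EE L_n(\psi)-n\int\psi\,d\nu\Bigr|\le C\log n,$$
$$\PP\bigl(|L_n(\psi)-\EE L_n(\psi)|\ge C\sqrt n\log^2n\bigr)\le Cn^{-2}.$$
\end{prop}

\begin{proof}
Set
$$X_k:=L_k(\psi)-L_{k-1}(\psi)=\frac1{2\pi}\int_U\Delta\psi\,\log|g_k| .$$
For $\ell\le k$, define $X_{k,\ell}$ by the same integral, with $g_k$ replaced by $g_{k,\ell}:=T_k\cdots T_{k-\ell+1}\cdot\infty$. It depends on $\ell$ consecutive letters and has the law of $X_\ell$. In particular $|X_{k,\ell}|\le2\ell$. We claim that
\begin{equation}\label{coupling}
\EE|X_k-X_{k,\ell}|\le Cn^{A'}k\,e^{-c\ell}\qquad\text{for all }k\ge\ell\ge1.
\end{equation}

Let $\varepsilon:=e^{-c_1\ell}$ with $c_1>0$ small. For $z\in U$, consider the event that $g_{k,\ell}(z)$ is within $\varepsilon^2$ of $g_k(z)$ and at distance at least $2\varepsilon$ from $0$ and $\infty$. By \eqref{forget} and~\eqref{holder}, it fails with probability at most $Ce^{-c\ell}$. On this event, $\log|g_k(z)|$ and $\log|g_{k,\ell}(z)|$ differ by at most $C\varepsilon$, because $\log|w|=\log d(w,0)-\log d(w,\infty)$. Both functions are quotients of monic polynomials of degree at most $k$, with roots in a fixed disc. So the logarithms of their moduli have norm at most $Ck$ in $L^2(U)$. The Cauchy--Schwarz inequality, applied on the set of pairs (point, sample) where the event fails, gives~\eqref{coupling}.

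Taking $\ell=k-1$ in~\eqref{coupling}, we see that $\EE X_k$ converges, at the rate $Cn^{A'}e^{-ck}$. Its limit is that of $\EE L_k(\psi)/k$, which is $\int\psi\,d\nu$. Now take $\ell:=\lceil C_2\log n\rceil$ with $C_2$ large. The first estimate follows from
$$L_n(\psi)=L_\ell(\psi)+\sum_{\ell<k\le n}X_k,\qquad|L_\ell(\psi)|\le\ell .$$

Moreover, replacing each $X_k$ in this sum by $X_{k,\ell}$ produces an error whose mean modulus is at most $n^{-2}$. The $X_{k,\ell}$ with $k$ in a given class modulo $\ell$ are independent. By Hoeffding's inequality, their sum deviates from its mean by at most $C\sqrt{n\ell\log n}$, outside an event of probability $n^{-3}$. Adding up the $\ell$ classes gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}(2)]
We may assume that $\chi$ is real and $|\chi|\le1$. Let $\vartheta$ be a smooth function with values in $[0,1]$, supported in $]-1,1[$, with $\vartheta(0)=1$. Put $\psi_y(z):=\chi(\operatorname{Re}z)\,\vartheta(\operatorname{Im}z/y)$. Let $A$ be given by Theorem~\ref{local}(1) for $B=2$. Non-real eigenvalues come in conjugate pairs. So, with probability $1-O(n^{-2})$,
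\begin{equation}\label{equal}
R_n(\chi)=L_n(\psi_y)\qquad\text{for all }y\le n^{-A}.
\end{equation}
Let $m_n:=\int\psi_{n^{-A}}\,d\nu$. Applying Proposition~\ref{linear} with $y=n^{-A}$ and with $y=(2n)^{-A}$, we find that $nm_n$ and $nm_{2n}$ are both within $C\log n$ of $\EE R_n(\chi)$. Hence $|m_n-m_{2n}|\le C(\log n)/n$. By dominated convergence, $m_n\to\int\chi\,d\nu_\RR$. Summing along $n,2n,4n,\dots$ gives
$$\Bigl|m_n-\int\chi\,d\nu_\RR\Bigr|\le C\,\frac{\log n}n,$$
which proves the estimate on $\EE R_n(\chi)$. The almost-sure estimate follows from~\eqref{equal}, Proposition~\ref{linear} and the Borel--Cantelli lemma.
\end{proof}

The convergence in Theorem~\ref{main} is now immediate. By approximation from a countable family, almost surely $R_n(\chi)/n\to\int\chi\,d\nu_\RR$ for all continuous $\chi$ with compact support in $\RR\setminus\mathcal C$. The eigenvalues are uniformly bounded. The upper limit of the proportion of eigenvalues within distance $\varepsilon$ of $\mathcal C$ is at most the $\nu$-measure of the closed $\varepsilon$-neighbourhood of $\mathcal C$. This tends to $0$ with $\varepsilon$, since $\nu$ has no atoms.

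\section{Positivity of the real mass}\label{positivity}

If $b_1>0$ almost surely, then $\nu(\RR)=1$. In the degenerate case, $J_n-a_1\mathrm{Id}$ is similar to a real skew-symmetric tridiagonal matrix with nonzero off-diagonal entries. Its eigenvalues are then simple and purely imaginary, so $J_n$ has at most one real eigenvalue. In the rest of this section we assume that $\PP(b_1<0)>0$. We need two facts, which are proved below.

\begin{prop}\label{sqrt}
Every open set meeting $\mathcal E$ contains a compact interval $J$, disjoint from $\mathcal C$, in which the expected number of eigenvalues of $J_n$ is at least $c\sqrt n$ for all large $n$.
\end{prop}

\begin{lemma}\label{nonempty}
Outside the degenerate case, $\mathcal E$ is not empty.
\end{lemma}

Let $O\subset\RR$ be an open set meeting $\mathcal E$, and let $J$ be given by Proposition~\ref{sqrt}. Take a smooth $\chi\ge0$, equal to $1$ on $J$ and supported in a compact interval of $O\setminus\mathcal C$. If $\nu_\RR(O)$ were zero, Theorem~\ref{local}(2) would give $\EE R_n(\chi)=O(\log n)$, contradicting the proposition. Therefore
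\begin{equation}\label{inclusion}
\overline{\mathcal E}\subset\operatorname{supp}\nu_\RR .
\end{equation}
Together with Lemma~\ref{nonempty}, this completes the proof of Theorem~\ref{main}.

\subsection{Winding numbers}
Signed counts are a classical source of lower bounds for real zeros. For random matrix products, Dunfield and Tiozzo~\cite{DT} used the linear drift of the signature of a braid to place roots of its Alexander polynomial on the unit circle. The signed count below may have no drift, and we use its fluctuations instead.

Fix $J=[x_1,x_2]$. For a continuous family $M:J\to GL_2(\RR)$, let $\sgn M$ be the sign of its determinant. Let $\theta(x)$ be a continuous determination of the argument of $M(x)e_1$, and set $W(M):=(\theta(x_2)-\theta(x_1))/\pi$. For a word $u$ we write $W(u)$ and $\sgn u$ for $W(M_u)$ and $\sgn M_u$. The first coordinate of $M(x)e_1$ vanishes when $\theta(x)\in\pi/2+\pi\mathbb Z$. Thus $P_n$ has at least $|W_n|-1$ zeros in $J$, where $W_n:=W(T_n\cdots T_1)$.

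\begin{lemma}\label{cocycle}
We have $|W(M'M)-(\sgn M')\,W(M)-W(M')|\le2$.
\end{lemma}

\begin{proof}
Let $\epsilon:=\sgn M'$. Lift the action of $M'(x)$ on arguments to maps $\Phi_x:\RR\to\RR$ depending continuously on $x$. Each $\Phi_x$ is monotone and satisfies $\Phi_x(\theta+\pi)=\Phi_x(\theta)+\epsilon\pi$. So, for given $\theta$ and $\theta'$, the number $\epsilon(\theta-\theta')$ and all the numbers $\Phi_x(\theta)-\Phi_x(\theta')$ lie in one interval $[j\pi,(j+1)\pi]$. With $\theta_i$ the arguments of $M(x_i)e_1$,
$$\pi W(M'M)=\bigl(\Phi_{x_2}(\theta_2)-\Phi_{x_2}(\theta_1)\bigr)+\bigl(\Phi_{x_2}(\theta_1)-\Phi_{x_1}(\theta_1)\bigr).$$
The first term is within $\pi$ of $\epsilon\pi W(M)$. The second is within $\pi$ of $\Phi_{x_2}(0)-\Phi_{x_1}(0)=\pi W(M')$.
\end{proof}

Applying the lemma twice, we get that for words $u,u'$ of the same sign and any words $p,q$,
\begin{equation}\label{switch}
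\bigl|W(puq)-W(pu'q)-(\sgn q)\bigl(W(u)-W(u')\bigr)\bigr|\le8 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{sqrt}]
The open set contains an interval, disjoint from $\mathcal C$, on which some word $v$ is elliptic. There $M_v(x)$ is conjugate, continuously in $x$, to the rotation by a continuous angle $\varphi(x)$. Since $2\cos\varphi=\tr M_v$ is a non-constant polynomial, we can choose $J=[x_1,x_2]$ in this interval with $\varphi(x_1)\ne\varphi(x_2)$. By Lemma~\ref{cocycle}, $|W(v^r)|\to\infty$ as $r\to\infty$.

Let $s$ be a letter with $b<0$. The words $sv^r$ and $v^rs$ have the same length and the same sign, and
$$W(sv^r)=W(v^r)+O(1),\qquad W(v^rs)=-W(v^r)+O(1).$$
Fix $r$ large, and let $m$ be this common length. By continuity, there are disjoint sets $\mathcal U,\mathcal U'\subset S^m$ of positive probability, consisting of words of one and the same sign, such that $W(u)-W(u')\ge9$ for all $u\in\mathcal U$ and $u'\in\mathcal U'$.

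Cut the first $n$ letters into blocks of length $m$ and a remainder. Let $\kappa>0$ be the smaller of the probabilities of $\mathcal U$ and $\mathcal U'$. Each block can be sampled as follows. With probability $2\kappa$ it is declared \emph{free}: we draw one word conditioned to lie in $\mathcal U$ and one conditioned to lie in $\mathcal U'$, and a fair coin selects one of them. Otherwise the block is drawn from the remaining part of its law.

Condition on everything except the coins, and let $N$ be the number of free blocks. The sign of the suffix following a given block does not depend on the coins. By~\eqref{switch}, we can therefore name the faces of each coin so that turning it from tails to heads increases $W_n$ by at least $1$, whatever the other coins show. The outcomes for which $W_n$ lies in a given interval $[t,t+1[$ thus form an antichain of $\{0,1\}^N$. As in Erd\H os's proof of the Littlewood--Offord lemma~\cite{Er}, Sperner's theorem bounds their conditional probability by $C/\sqrt{N+1}$. The conditional mean of $|W_n|$ is hence at least $c\sqrt N-C$. Since $N$ is binomial with mean $2\kappa\lfloor n/m\rfloor$, we get $\EE|W_n|\ge c\sqrt n-C$.
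\end{proof}

\subsection{Existence of an elliptic word}

\begin{proof}[Proof of Lemma~\ref{nonempty}]
A letter $(a,b)$ with $b>0$ is elliptic at $a$. If there is no such letter, $S$ contains two letters $(a,-t)$ and $(a',-t')$ with $\delta:=|a-a'|>0$ and $0<t\le t'$. Words of even length have determinant $1$, and their traces tend to $+\infty$ with $x$. So it suffices to find an even word whose trace is less than $2$ at some real point. Put
$$Q:=\begin{pmatrix}x-a&t\\1&0\end{pmatrix},\qquad Q':=\begin{pmatrix}x-a'&t'\\1&0\end{pmatrix}.$$

If $\delta>2(\sqrt{t'}-\sqrt t)$, take $x=(a+a')/2$. Then $\tr(QQ')=t+t'-\delta^2/4<2\sqrt{tt'}$, as required.

Otherwise $t'>t$ and $\delta\sqrt t<t'-t$. Take $x$ strictly between $a$ and $a'$, close to $a$. Let $p,q$ be the eigenvalues of $Q$, and $p',q'$ those of $Q'$, with $|p|>|q|$ and $|p'|>|q'|$. The eigenvector for an eigenvalue $\lambda$ is $(\lambda,1)$. Computing the trace of the product of the two dominant spectral projections, we get
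$$\lim_{r\to\infty}\frac{\tr(Q^{2r}Q'^{\,2r})}{(pp')^{2r}}=\frac{(p'-q)(p-q')}{(p-q)(p'-q')}.$$
We have $pq<0$ and $p'q'<0$. Also $pp'<0$, because $p$ and $p'$ have the signs of $x-a$ and $x-a'$. As $x\to a$, both $|p|$ and $|q|$ tend to $\sqrt t$. On the other hand, $\lambda^2-(a-a')\lambda-t'$ is negative at $\lambda=\pm\sqrt t$. Hence $|q'|>|p|$ for $x$ close to $a$. It follows that $p'-q$, $p-q'$ and $p'-q'$ have the sign of $p'$, whereas $p-q$ has the sign of $p$. The limit is therefore negative, and so is the trace for large $r$.
\end{proof}

\section{Intervals without elliptic words}\label{converse}

To reverse the inclusion~\eqref{inclusion}, we compare $P_n$ with the trace of $M:=T_n\cdots T_1$. Let $A$ be given by Theorem~\ref{local}(1) for $B=1$. Consider a regular grid of $I$, containing the endpoints, with step between $n^{-A}/2$ and $n^{-A}$.

\begin{lemma}\label{trace}
With probability tending to $1$, we have $|\tr M|\ge e^{cn}$ at all points of the grid, and the number of sign changes of $\tr M$ along the grid differs by at most $4\sqrt n$ from the number of zeros of $P_n$ in $I$.
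\end{lemma}

\begin{proof}
The entry $M_{11}$ is a positive multiple of $P_n$. Since $g_n=M_{11}/M_{21}$ and $h_0=-M_{12}/M_{11}$,
\begin{equation}\label{ratio}
\frac{\tr M}{M_{11}}=1-\frac{h_0}{g_n}+\frac{\det M}{M_{11}^2}.
\end{equation}
Let $\ell:=\lfloor\sqrt n\rfloor$. The functions $\tilde g:=g_{n,\ell}$ and $\tilde h:=T_1^{-1}\cdots T_\ell^{-1}\cdot0$ are independent. Take $K>(A+1)/\beta$. By Lemma~\ref{basic} and a union bound, with probability tending to $1$, the following holds at every point of the grid:
\begin{itemize}
\item the four points $0,\infty,\tilde g,\tilde h$ are at mutual distances at least $n^{-K}$;
\item $d(g_n,\tilde g)$ and $d(h_0,\tilde h)$ are at most $e^{-c\ell}$;
\item $|Me_1|\ge e^{cn}$.
\end{itemize}
Then $|M_{11}|=|Me_1|\,d(g_n,0)$ is exponentially large. We also have $|1-\tilde h/\tilde g|\ge n^{-2K}$, and the right-hand side of~\eqref{ratio} equals $1-\tilde h/\tilde g+o(n^{-2K})$. This gives the lower bound on $|\tr M|$. It also shows that $\tr M/P_n$ has, on the grid, the sign of the rational function $1-\tilde h/\tilde g$. The latter has degree at most $2\ell$, so it changes sign at most $4\ell$ times.

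Finally, on the event of Theorem~\ref{local}(1), each cell of the grid contains at most one zero of $P_n$, counted with multiplicity. The zeros of $P_n$ in $I$ then correspond exactly to its sign changes along the grid.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{support}]
Let $I$ be a compact interval disjoint from $\mathcal E\cup\mathcal C$. For even $n$, we have $\det M=1$ with probability $(1+(\EE\sgn b_1)^n)/2\ge1/2$. On this event $\tr M$ cannot vanish on $I$. By Lemma~\ref{trace}, for large even $n$, the interval $I$ contains at most $4\sqrt n$ eigenvalues with probability at least $1/4$. By Theorem~\ref{main}, $\nu_\RR$ gives no mass to the interior of $I$. Since $\nu(\mathcal C)=0$, the support of $\nu_\RR$ is contained in $\overline{\mathcal E}$.
\end{proof}

\section{Connections with the paper of Amir, Hatano and Nelson}\label{connections}

\subsection{Condensation on the two axes}
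In~\cite{AHN} the diagonal is zero. The off-diagonal entries are i.i.d., take both signs, and have modulus uniformly distributed in $[u,1]$, where $0<u\le1$. The Feinberg--Zee matrix corresponds to $u=1$ and fair signs.

\begin{corollary}\label{signs}
For these matrices, with open boundary conditions, the proportions of real and of purely imaginary eigenvalues converge almost surely to positive limits. These limits are equal when the signs are fair. The restrictions of $\nu$ to the two axes have supports $[-2,2]$ and $[-2i,2i]$. In particular, $\nu$ is not absolutely continuous.
\end{corollary}

\begin{proof}
The eigenvalues have modulus at most $2$, and $S$ contains the letters $(0,1)$ and $(0,-1)$. The first one is elliptic on $]-2,2[$, so Theorems~\ref{main} and~\ref{support} give the statements about the real axis. Replacing $J_n$ by $iJ_n$ changes each $b_k$ into $-b_k$, which gives those about the imaginary axis.
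\end{proof}

Many of the simulations in~\cite{AHN} are made on a ring, that is, with two additional random entries in the corners. When all the entries are signs, the characteristic polynomial of the ring differs from $\tr M$ by a constant of modulus at most $2$. Apply Lemma~\ref{trace} on finitely many disjoint intervals carrying almost all the mass of $\nu_\RR$. We obtain that, for every $\varepsilon>0$, the ring has at least $(\nu(\RR)-\varepsilon)n$ real eigenvalues with probability tending to $1$.

\subsection{The proportion and the Lyapunov exponent}
For $w\in\CC$ and $y>0$,
$$\int_\RR\bigl(\log|x+iy-w|-\log|x-w|\bigr)\,dx=\pi\bigl(|y-\operatorname{Im}w|-|\operatorname{Im}w|\bigr).$$
We integrate this against $\nu$, which is invariant under complex conjugation, and obtain
$$\frac1{\pi y}\int_\RR\bigl(\gamma(x+iy)-\gamma(x)\bigr)\,dx=\int\Bigl(1-\frac{|\operatorname{Im}w|}y\Bigr)_+d\nu(w)\xrightarrow[y\to0]{}\nu(\RR).$$
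The limiting proportion of real eigenvalues is thus the total normal derivative of the Lyapunov exponent along the real axis, divided by $\pi$. Our proof of its positivity is not quantitative: the value close to $0.2$ reported in~\cite{AHN} remains a numerical estimate.

\end{document}
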